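# The parabolic Dirichlet problem for coefficients that are almost periodic in one direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^p$ Dirichlet problem for $\partial_t-\operatorname{div}A\nabla$ above a Lipschitz graph is well posed for large $p$ when $A$ is almost periodic in the transversal variable, under square-Dini conditions at small and large scales. The real matrix $A$ may be nonsymmetric, and merely measurable in time and in the tangential variables. If $A$ is symmetric and time-independent, the range is $2-\delta<p<\infty$. We also prove that, for arbitrary bounded measurable elliptic coefficients, the parabolic measure of almost every parallel half-space is absolutely continuous.

## 1. Introduction

Let $n\ge1$ and $d=n+1$. Write $X=(x,\lambda)\in\mathbb R^n\times\mathbb R$, and let $e$ be the unit vector in the $\lambda$ direction. Throughout, $A(X,t)$ is a real measurable $d\times d$ matrix on $\mathbb R^{d+1}$ with
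$$A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|.\tag{1.1}$$
Put $\mathcal H=\partial_t-\operatorname{div}A\nabla$ and $\mathcal H^*=-\partial_t-\operatorname{div}A^T\nabla$. Let $D=\{(x,\lambda,t):\lambda>\phi(x)\}$ with $\phi$ Lipschitz, and let $N$ be the nontangential maximal operator.

We call $(D_p)$ *well posed* if every $f\in L^p(\partial D)$ is the a.e. nontangential limit of a unique solution of $\mathcal Hu=0$ in $D$ with $Nu\in L^p$, and $\|Nu\|_p\le C\|f\|_p$.

### Known results

1. Castro and Strömqvist [CS] proved well-posedness for $2-\delta<p<\infty$ when $A$ is symmetric, time-independent, and periodic and square-Dini continuous in $\lambda$. The elliptic theorem is due to Dahlberg and to Kenig and Shen [KS]. Litsgård and Nyström [LN] deduced the parabolic theorem from the elliptic one.
2. For $A$ independent of $\lambda$, Auscher, Egert and Nyström [AEN] proved solvability for some $p<\infty$, allowing nonsymmetry and time dependence. The elliptic case is in [KKoPT, HKMP].
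3. Nyström [N2] recently treated time-dependent $A$ that is periodic in **all** spatial variables and has a square-Dini boundary trace. He obtains some $p<\infty$ in general, and $p=2$ for symmetric $A$ whose trace is uniformly continuous in time. He points out that his argument needs the tangential periodicity. See [SZ] for large-scale elliptic estimates with periodic coefficients.
4. No fixed exponent works for all $\lambda$-independent matrices, if either symmetry [KKoPT] or time independence [N3] is dropped.

To my knowledge, the case of periodicity in $\lambda$ alone was open for time-dependent coefficients, and also for nonsymmetric time-independent ones.

### New results

Given a matrix $A_0(x,t)$, define
$$\theta(r)=\operatorname*{ess\,sup}_{0<\lambda-\phi(x)<r}|A(x,\lambda,t)-A_0(x,t)|,\qquad 
\rho(r)=\sup_{h\in\mathbb R}\ \inf_{|h'|\le r}\|A(\cdot+he)-A(\cdot+h'e)\|_\infty .$$
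The second quantity is a one-directional version of the almost-periodicity modulus in [AS].

**Theorem 1.** *Assume (1.1) and, for some $A_0$ and $r_0>0$,*
$$\int_0^{r_0}\theta(r)^2\frac{dr}r+\int_{r_0}^\infty\rho(r)^2\frac{dr}r\le K<\infty.\tag{1.2}$$

*(a) Parabolic measure belongs to $A_\infty$, and there is $p_0<\infty$ such that $(D_p)$ is well posed for $p_0<p<\infty$.*

*(b) If $A$ is symmetric and time-independent, one can take $p_0<2$.*

*The exponent $p_0$ depends only on $n,\Lambda,K,\|\nabla\phi\|_\infty$. The constant in $(D_p)$ depends only on these and $p$.*

If $A$ has period $r_0$ in $\lambda$, the second integral vanishes. So (a) settles the case of transversal periodicity, and it contains the $A_\infty$ theorems of [AEN] and [N2]. By item 4, $p_0$ cannot be replaced by a universal number. Part (b) contains [CS, Theorem 1.1].

Both parts go beyond periodicity. For example, let $A=B(x,\lambda\nu,t)$, where $B$ is $\mathbb Z^m$-periodic and uniformly Hölder in its middle variable and $\nu$ is Diophantine. Then $\rho$ decays like a power of $r$.

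The constants do not depend on $r_0$. Hence, if $A$ satisfies (1.2) and is square-Dini continuous in $\lambda$, the estimates hold for $A(X/\varepsilon,t/\varepsilon^a)$ uniformly in $\varepsilon$ and $a$.

**Theorem 2.** *Assume only (1.1), and let $\omega_h^P$ be the parabolic measure of $\{\lambda>h\}$. For almost every $h$ and every pole $P$, the measures $\omega^P_h$ and $dx\,dt$ are mutually absolutely continuous on $\{t<t_P\}$. Moreover, there are $q>1$ and $C$, depending only on $n,\Lambda$, such that for $R>0$ and $P=(0,3R/2,100R^2)$ the densities satisfy*
$$\frac1R\int_{|h|<R/4}\ \int_{|x|_\infty<R/4,\ |t|<R^2/8}(k^P_h)^q\,dx\,dt\,dh\le CR^{-(n+2)(q-1)}.$$

Thus singular measures such as those of [CFK] occur only at a null set of heights.

Both theorems use a number $\alpha(Q)$ that measures how far $A$ is from homogenizing on a cube $Q$. Section 3 shows that these numbers satisfy a Carleson condition in the whole space, for *every* $A$. Sections 4 and 5 show that a Carleson condition on the Whitney cubes alone implies $A_\infty$. Almost periodicity, or averaging in $h$, converts the first condition into the second. Using homogenization in place of small oscillation was proposed, for particular locally periodic elliptic coefficients, in [DGQM].

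We do not claim that the condition on $\rho$ is optimal, and we do not recover the exponent $2$ of [N2] for time-dependent, fully periodic coefficients.

## 2. Notation and standard facts

The map $(x,\lambda,t)\mapsto(x,\lambda+\phi(x),t)$ preserves all the hypotheses up to constants, so we take $\phi=0$. Implicit constants depend on $n,\Lambda$, and also on $K$ when (1.2) is assumed.

A *cube* $Q$ of side $\ell=\ell(Q)$ is a product of half-open spatial intervals of length $\ell$ and a half-open time interval of length $\ell^2$. Its concentric parabolic dilates are $cQ$, and $\mathcal D(Q)$ is the family of its parabolic dyadic subcubes. Boundary cubes, in the variable $z=(x,t)$, are denoted by $\Delta$. In $\Delta\times I$, the interval $I$ is the range of $\lambda$. Averages are written $\langle f\rangle_E$.

We freely use the energy, Caccioppoli, De Giorgi–Nash–Moser and Harnack estimates, and the maximum principle for bounded solutions in a half-space. We also use the Poincaré inequality for solutions, $\|u-\langle u\rangle_Q\|_{L^2(Q)}\lesssim\ell\|\nabla u\|_{L^2(Q)}$, on cubes and on boxes of bounded eccentricity.

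Let $\omega=\omega_0$. If $\Delta$ has centre $(x_0,t_0)$ and side $R$, a *pole for $\Delta$* is a point $(x_0,\lambda,t_0+100R^2)$ with $R\le\lambda\le2R$. The following facts hold under (1.1); see [FSY, N1], and [AEN, N2] for nonsymmetric $A$.

**(F1)** If $Z$ lies at height $s\le2\ell(\Delta)$ above the centre of $\Delta$, then $\omega^Z(\Delta)\gtrsim1$ and $\omega^Z(\Delta^c)\lesssim(s/\ell(\Delta))^\gamma$, where $\gamma=\gamma(n,\Lambda)>0$. Also $\omega^P(\Delta)\gtrsim1$ for a pole $P$ for $\Delta$.

**(F2)** Let $\Delta'\subset\Delta$ have poles $P'$ and $P$. Then $\omega^P(3\Delta')\lesssim\omega^P(\Delta')$, and $\omega^P(E)\approx\omega^P(\Delta')\,\omega^{P'}(E)$ for Borel $E\subset\Delta'$.

We say that $(RH_q)$ holds if, for every $\Delta$ with pole $P$, the measure $\omega^P$ has a density $k^P$ on $\Delta$ with $\langle (k^P)^q\rangle_\Delta^{1/q}\le C/|\Delta|$. By (F2) this is the usual reverse Hölder condition. The class $A_\infty$ corresponds to $(RH_q)$ for some $q>1$.

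**Lemma 2.1.** *If $(RH_q)$ holds, there is $p_0<q'$ such that $(D_p)$ is well posed for $p_0<p<\infty$.*

*Proof.* Put $u_f(P)=\int f\,d\omega^P$. The condition self-improves, and gives $\|Nu_f\|_p\le C\|f\|_p$ in such a range ([N1, Theorem 6.2], [AEN, §1.3]). Existence follows by density.

For uniqueness, let $Nu\in L^p$ and $u\to0$ nontangentially a.e. Then $u$ is bounded on each $\{\lambda\ge s\}$. Let $f_s$ be the nontangential maximal function of $u$ truncated at height $2s$. By (F1), $|u|\le Cu_{f_s}$ on $\{\lambda=s\}$, and hence on $\{\lambda\geq s\}$. By dominated convergence $\|f_s\|_p\to0$ as $s\to0$. So $u=0$. ∎

We use Gehring's lemma, for Euclidean or parabolic cubes, in the following form [GS]. Suppose $0\le g\in L^2(Q_0)$ and $\langle g^2\rangle_Q^{1/2}\le C_0\langle g\rangle_{3Q}$ whenever $3Q\subset Q_0$. Then there is $\delta>0$ such that $\langle g^{2+\delta}\rangle_{cQ_0}^{1/(2+\delta)}\le C_c\langle g^2\rangle_{Q_0}^{1/2}$ for each $c<1$. The next consequence is a variant of a criterion of Bennewitz and Lewis [BL].

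**Lemma 2.2.** *Let $\nu$ be a finite measure on $Q_0$ that dominates the measure with density $k\ge0$. Suppose $\nu(Q)/|Q|\le C_0\langle k^{1/2}\rangle_{3Q}^2$ whenever $3Q\subset Q_0$. Then $\nu$ has a density $g$ on $\frac12Q_0$, and $\langle g^q\rangle_{Q_0/2}^{1/q}\le C\nu(Q_0)/|Q_0|$. Here $q>1$ and $C$ depend only on $C_0$ and the dimension.*

*Proof.* The functional $k\mapsto\langle k^{1/2}\rangle_{3Q}^2$ is concave. Hence, for small $\varepsilon$, the mollifications $\nu_\varepsilon$ satisfy $\langle\nu_\varepsilon\rangle_Q\le C_0\langle\nu_\varepsilon^{1/2}\rangle_{3Q}^2$ whenever $3Q\subset\frac34Q_0$. Apply Gehring's lemma to $\nu_\varepsilon^{1/2}$ and let $\varepsilon\to0$. ∎

## 3. Every operator homogenizes on most cubes

For $Z=(X,t)$ let $\|Z\|=|X|+|t|^{1/2}$. For $g\in L^2(\mathbb R^{d+1})$ put
$$[g]=\sup_{Z\ne0}\frac{\|g(\cdot+Z)-g\|_2}{\|Z\|},\qquad \|g\|_E^2=\int(|\zeta|^2+|\tau|)\,|\hat g(\zeta,\tau)|^2\,d\zeta\,d\tau .$$
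Let $B$ be a spatial cube, and norm $H^1_0(B)$ by the gradient. For $g\in L^2(\mathbb R;H^1_0(B))$, Plancherel's theorem gives
$$[g]\lesssim\|g\|_E\lesssim\|\nabla g\|_2+\|\partial_tg\|_{L^2(\mathbb R;H^{-1}(B))}.\tag{3.1}$$

For a vector field $F\in L^2(Q)$ define the weak norm
$$\|F\|_{Q,*}=\sup\Big\{\int F\cdot\varphi:\ \varphi=0\text{ off }Q,\ [\varphi]\le1\Big\}.$$
It increases with $Q$. Translating $\varphi$ by $\ell(Q)e$ shows that $\|\varphi\|_2\le\ell(Q)[\varphi]$, so
$$\|F\|_{Q,*}\le\ell(Q)\|F\|_{L^2(Q)}.\tag{3.2}$$

**Definition.** For $\xi\in\mathbb R^d$ let
$$\alpha_Q(\xi)=\frac1{\ell(Q)|Q|^{1/2}}\inf_{v,\bar J}\Big(\|v-\xi\cdot X\|_{L^2(Q)}+\|A^T\nabla v-\bar J\|_{Q,*}\Big).$$
The infimum is over $\bar J\in\mathbb R^d$ and solutions of $\mathcal H^*v=0$ in the interior of $Q$ with $v,\nabla v\in L^2(Q)$. This is a seminorm in $\xi$. Put $\alpha(Q)=\alpha^A(Q)=\max_{|\xi|=1}\alpha_Q(\xi)$.

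Measuring fluxes in weak norms is standard in quantitative homogenization [AKM].

Let $f_{\xi,Q}$ solve $\mathcal H^*f=0$ in $Q$, with $f=\xi\cdot X$ on the lateral boundary and at the final time. The energy estimate and the lateral condition give
$$\langle|\nabla f_{\xi,Q}|^2\rangle_Q\le C_1^2|\xi|^2,\qquad\langle\nabla f_{\xi,Q}\rangle_Q=\xi,\qquad C_1=1+\Lambda^2.\tag{3.3}$$

**Lemma 3.1.**

*(a) $\alpha(Q)\lesssim1$.*

*(b) If $Q\subset Q'$ and $\ell(Q')\le4\ell(Q)$, then $\alpha(Q)\lesssim\alpha(Q')$.*

*(c) If $B$ also satisfies (1.1), then $\alpha^A(Q)\lesssim\alpha^B(2Q)+\|A-B\|_{L^\infty(Q)}$.*

*Proof.* For (a), take $v=f_{\xi,Q}$ and $\bar J=0$. For (b), restrict a competitor to $Q$.

For (c), take a nearly optimal pair $(v,\bar J)$ for $B$ on $2Q$, with $|\xi|=1$. By (a) and Caccioppoli's inequality, $\|\nabla v\|_{L^2(Q)}\lesssim|Q|^{1/2}$. Let $v'$ solve the adjoint equation for $A$ in $Q$, with the lateral and final values of $v$. Then $\|\nabla(v'-v)\|_{L^2(Q)}\lesssim\|A-B\|_{L^\infty(Q)}|Q|^{1/2}$. Use the pair $(v',\bar J)$, Poincaré's inequality and (3.2). ∎

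The first estimate in the next lemma is of Dorronsoro type.

**Lemma 3.2.** *Summing over a dyadic grid of $\mathbb R^{d+1}$, we have*
$$\sum_Q\ell(Q)^{-2}\inf_{c}\|g-\langle\nabla g\rangle_Q\cdot X-c\|^2_{L^2(16Q)}\lesssim\|g\|_E^2,\qquad
\sum_Q\ell(Q)^{-2}\inf_{\bar J}\|F-\bar J\|^2_{16Q,*}\lesssim\|F\|_2^2 .$$

*Proof.* Let $b_k(g)^2$ and $c_k(F)^2$ be the two sums restricted to $\ell(Q)=2^k$. Both $b_k$ and $c_k$ are seminorms. Let $g_j,F_j$ be the Fourier projections onto $\{2^{-j}\le|\zeta|+|\tau|^{1/2}<2^{1-j}\}$, so that $\|g_j\|_E\approx2^{-j}\|g_j\|_2$. By Young's convolution inequality it suffices to prove
$$b_k(g_j)\lesssim2^{-|j-k|/2}\|g_j\|_E,\qquad c_k(F_j)\lesssim2^{-|j-k|}\|F_j\|_2 .$$

If $j\ge k$, both follow from the ordinary Poincaré inequality in space-time, together with (3.2):
$$b_k(g_j)\lesssim2^k\|\nabla^2g_j\|_2+2^k\|\partial_tg_j\|_2+4^k\|\partial_t\nabla g_j\|_2,\qquad c_k(F_j)\lesssim2^k\|\nabla F_j\|_2+4^k\|\partial_tF_j\|_2 .$$

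Now let $j<k$. On an interval $I$ one has $|\int_If'|^2\lesssim|I|^{-1}\int_I|f|^2+\int_I|f||f'|$. Applying this in each spatial direction gives
$$|Q|\,|\langle\nabla g_j\rangle_Q|^2\lesssim4^{-k}\int_Q|g_j|^2+2^{-k}\int_Q|g_j||\nabla g_j|.$$
Taking $c=0$, we get $b_k(g_j)^2\lesssim2^{j-k}\|g_j\|_E^2$.

For $c_k$, let $\varphi=\sum_{\ell(Q)=2^k}\varphi_Q$ be a finite sum with $\varphi_Q$ supported in $16Q$. For each $Z$ the sets $16Q\cup(16Q-Z)$ have uniformly bounded overlap, so $[\varphi]^2\lesssim\sum[\varphi_Q]^2$. Averaging $\|\varphi(\cdot+Z)-\varphi\|_2^2$ over $\|Z\|\le2^j$ and using Plancherel's theorem gives $\|\varphi_j\|_2\lesssim2^j[\varphi]$. Thus
$$\sum_Q\int F_j\cdot\varphi_Q\lesssim2^j\|F_j\|_2\Big(\sum_Q[\varphi_Q]^2\Big)^{1/2}.$$
By duality, $c_k(F_j)\lesssim2^{j-k}\|F_j\|_2$. ∎

**Proposition 3.3.** *For every $A$ satisfying (1.1) and every cube $Q_0$,*
$$\sum_{Q\in\mathcal D(Q_0)}\alpha(16Q)^2|Q|\lesssim|Q_0|.$$

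*Proof.* We use the sector decomposition and stopping time from the solution of the Kato problem [AHLMT].

*Step 1: test functions.* Fix $|\xi|=1$ and $Q_1\in\mathcal D(Q_0)$. Let $f=f_{\xi,Q_1}$ and $g=f-\xi\cdot X$. Reflect $g$ evenly across the initial time of $Q_1$ and extend it by zero. Since $g$ vanishes at the final time, (3.1) and (3.3) give $\|g\|_E^2\lesssim|Q_1|$.

If $16Q\subset Q_1$, then $f-c$ is a competitor in the definition of $\alpha_{16Q}$ for every constant $c$. Lemma 3.2, applied to $g$ and $F=1_{Q_1}A^T\nabla f$, therefore yields
$$\sum_{Q\in\mathcal D(Q_1),\ 16Q\subset Q_1}\alpha_{16Q}\big(\langle\nabla f\rangle_Q\big)^2|Q|\lesssim|Q_1|.\tag{3.4}$$

*Step 2: stopping.* Put $L^2=8C_1^4$. The stopping cubes are the maximal $Q\in\mathcal D(Q_1)$ with $\xi\cdot\langle\nabla f\rangle_Q<\frac12$ or $|\langle\nabla f\rangle_Q|>L$. Let $B_1$ be the union of those of the first kind and $B_2$ the union of the others. By (3.3), $|B_2|\le|Q_1|/(8C_1^2)$ and
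$$|Q_1|=\int_{Q_1}\xi\cdot\nabla f\le\tfrac12|Q_1|+C_1|Q_1|^{1/2}|Q_1\setminus B_1|^{1/2}.$$
So the stopping cubes have total volume at most $(1-1/(8C_1^2))|Q_1|$.

*Step 3: sectors.* For each $Q$ let $\xi_Q$ be a unit vector maximizing $\alpha_{16Q}$. A supporting functional of this seminorm at $\xi_Q$ has norm at most $\alpha(16Q)$ and takes that value at $\xi_Q$. Hence
$$\alpha_{16Q}(\eta)\ge\alpha(16Q)\,\xi_Q\cdot\eta\qquad(\eta\in\mathbb R^d).$$
Let $\mathcal S_\xi=\{Q\in\mathcal D(Q_0):|\xi_Q-\xi|\le1/(4L)\}$. If $Q\in\mathcal S_\xi\cap\mathcal D(Q_1)$ lies in no stopping cube, then $\alpha_{16Q}(\langle\nabla f\rangle_Q)\ge\alpha(16Q)/4$. The volumes of the cubes $Q\in\mathcal D(Q_1)$ with $16Q\not\subset Q_1$ sum to $O(|Q_1|)$. By (3.4) and Lemma 3.1(a), the sum of $\alpha(16Q)^2|Q|$ over all unstopped $Q\in\mathcal S_\xi\cap\mathcal D(Q_1)$ is $O(|Q_1|)$.

Start with $Q_1=Q_0$ and repeat inside each stopping cube. Step 2 gives a geometric series, so the sum over $\mathcal S_\xi$ is $O(|Q_0|)$. A bounded number of families $\mathcal S_\xi$ cover $\mathcal D(Q_0)$. ∎

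## 4. From homogenization to parabolic measure

Let $\Delta$ have side $R$. Let $\mathcal W(\Delta)$ consist of the cubes $W\in\mathcal D(\Delta\times[0,R))$ contained in $\{16\ell(W)\le\lambda<32\ell(W)\}$. These Whitney cubes partition $\Delta\times(0,R)$. Put
$$\mu_W=\frac{|W|}{\ell(W)},\qquad M(\Delta)=\frac1{|\Delta|}\sum_{W\in\mathcal W(\Delta)}\alpha(4W)^2\mu_W .$$
Within one generation, $\sum\mu_W=16|\Delta|$.

**Proposition 4.1.** *If $\mathcal Hu=0$ and $|u|\le1$ in $\{\lambda>0\}$, then*
$$\int_{\Delta\times(0,R)}\lambda|\nabla u|^2\lesssim(1+M(\Delta))|\Delta|.$$

*Proof.* Normalize $\Delta=[0,1)^{n+1}$ and assume $M:=1+M(\Delta)<\infty$. Extend $\mathcal W(\Delta)$, by the same rule, to a Whitney partition of the half-space. Take a smooth partition of unity $\chi_W\ge0$ with $\operatorname{supp}\chi_W\subset2W$, $\int\chi_W\approx|W|$, and the usual parabolic derivative bounds. Write $\ell=\ell(W)$, and set
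$$\alpha_W=\alpha(4W)+\ell,\qquad s_W=\ell\,\langle|\nabla u|^2\rangle_{4W}^{1/2}.$$
Then $\sum_{\mathcal W(\Delta)}\alpha_W^2\mu_W\lesssim M$, and $s_W\lesssim1$ by Caccioppoli's inequality. Fix $\varepsilon>0$ and a small $\alpha_0=\alpha_0(n,\Lambda)$. Let
$$\mathcal G=\{W\in\mathcal W(\Delta):\ \ell\ge\varepsilon,\ \alpha_W\le\alpha_0\}.$$

*Step 1: local height functions.* For $W\in\mathcal G$ choose an adjoint solution $v_W=\lambda+w_W$ in $4W$, with flux $J_W=A^T\nabla v_W$, and a vector $\bar J_W$, such that
$$\|w_W\|_{L^2(4W)}+\|J_W-\bar J_W\|_{4W,*}\lesssim\alpha_W\ell|W|^{1/2}.\tag{4.1}$$
Put $a_W=\bar J_W\cdot e$. We claim that, for $W,W'\in\mathcal G$,
$$|\bar J_W|\lesssim1,\qquad a_W\gtrsim1,\qquad v_W\ge\lambda/2\ \text{ on }2W,\tag{4.2}$$
$$|\bar J_W-\bar J_{W'}|\lesssim\alpha_W+\alpha_{W'}\quad\text{if }2W\cap2W'\ne\emptyset.\tag{4.3}$$

Caccioppoli's inequality gives $\|J_W\|_{L^2(2W)}\lesssim|W|^{1/2}$. Since $[\chi_W]\lesssim\ell^{-1}|W|^{1/2}$, we have $\int\chi_W(J_W-\bar J_W)=O(\alpha_W|W|)$. This bounds $\bar J_W$.

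Testing $\partial_tw_W=-\operatorname{div}J_W$ with $w_W\chi_W$ gives $\int\chi_WJ_W\cdot\nabla w_W=O(\alpha_W|W|)$. Also
$$J_W\cdot\nabla v_W\ge\Lambda^{-1}|\nabla v_W|^2\ge\Lambda^{-1}(1+2\partial_\lambda w_W),$$
and $\int\chi_W\partial_\lambda w_W=O(\alpha_W|W|)$. Hence $a_W\ge\Lambda^{-1}-C\alpha_0$.

By De Giorgi–Nash, $w_W/\ell$ satisfies a uniform scale-invariant Hölder bound on $3W$. Its $L^2$ average is $O(\alpha_0)$. So $|w_W|\le\ell$ on $2W$ if $\alpha_0$ is small. This proves (4.2).

For (4.3), note that $4W\cap4W'$ contains a cube $Q$ of side comparable to $\ell$. Caccioppoli's inequality for $v_W-v_{W'}$ gives $\|J_W-J_{W'}\|_{L^2(Q/2)}\lesssim(\alpha_W+\alpha_{W'})|W|^{1/2}$. Now test (4.1) with a bump function supported in $\frac12Q$.

*Step 2: gluing.* Call $W'$ a neighbour of $W$ if $4W\cap4W'\neq\emptyset$. Call $W$ *interior* if all its neighbours lie in $\mathcal G$, *exterior* if none does, and an *edge* cube otherwise. In these three cases put, respectively,
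$$\beta_W=\sum_{W'\text{ neighbour}}\alpha_{W'},\qquad\beta_W=0,\qquad\beta_W=1.$$
Then
$$\sum_W\beta_W^2\mu_W\lesssim M.\tag{4.4}$$
Indeed, the edge cubes with a neighbour $W'\in\mathcal W(\Delta)$ satisfying $\alpha_{W'}>\alpha_0$ contribute $O(M)$. Every other edge cube has $\ell\approx1$, or has $\ell\approx\varepsilon$, or projects within distance $C\ell$ of $\partial\Delta$. The first two types contribute $O(1)$. The last type contributes $O(\ell)$ in the generation of side $\ell$.

Define the compactly supported functions
$$\Theta=\sum_{\mathcal G}\frac{\chi_Wv_W}{a_W},\qquad m=\sum_{\mathcal G}\frac{\chi_W}{a_W},\qquad b=\sum_{\mathcal G}\frac{\chi_W\bar J_W}{a_W}.$$
Then $\Theta\ge0$, and $\Theta\gtrsim\lambda$ on $4W$ for interior $W$. By (4.2) and (4.3), every derivative of $m$ or $b$ of parabolic order $j\ge1$ is $O(\beta_W\ell^{-j})$ on $W$. The reason for dividing by $a_W$ is that $b\cdot e=\sum_{\mathcal G}\chi_W$. Thus $\partial_\lambda(b\cdot e)$ vanishes off the edge cubes.

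*Step 3: Green's identity.* Let $U=u^2/2$. Test the equation for $u$ with $uv_W\chi_W$, and the equation for $v_W$ with $U\chi_W$. Both solutions are locally bounded, so mollification in time justifies this. The result is
$$\int v_W\chi_WA\nabla u\cdot\nabla u=-\int v_WA\nabla U\cdot\nabla\chi_W+\int U\,(v_W\partial_t\chi_W+J_W\cdot\nabla\chi_W).$$
Both $v_W\partial_t\chi_W+J_W\cdot\nabla\chi_W$ and $\lambda\partial_t\chi_W+\bar J_W\cdot\nabla\chi_W$ have integral zero. Put $c_W=\langle u\rangle_{4W}^2/2$. Dividing by $a_W$ and summing gives $\int\Theta A\nabla u\cdot\nabla u=T_1+T_2+T_3$, where
$$\begin{aligned}
T_1&=-\int A\nabla U\cdot\Big(\lambda\nabla m+\sum_{\mathcal G}a_W^{-1}w_W\nabla\chi_W\Big),\\
T_2&=\sum_{\mathcal G}a_W^{-1}\int(U-c_W)\big(w_W\partial_t\chi_W+(J_W-\bar J_W)\cdot\nabla\chi_W\big),\\
T_3&=\int U\,(\lambda\partial_tm+\operatorname{div}b).
\end{aligned}$$

*Step 4: estimates.* Let $S=\sum_W\beta_Ws_W\mu_W$. Since $\alpha_W\le\beta_W$ on $\mathcal G$, (4.1) and the bound on $\nabla m$ give $|T_1|\lesssim S$.

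For $T_2$, take a cutoff $\eta$ supported in $4W$ and equal to $1$ on $2W$. Put $g=\eta(u-\langle u\rangle_{4W})$. The equation for $u$, Poincaré's inequality and (3.1) give
$$[g]+\ell^{-1}\|g\|_2\lesssim\|\nabla u\|_{L^2(4W)}.$$
On $2W$ we have $U-c_W=\langle u\rangle_{4W}\,g+g^2/2$, and $|g|\le2$ everywhere. Therefore
$$\big[(U-c_W)\nabla\chi_W\big]+\|(U-c_W)\partial_t\chi_W\|_2\lesssim\ell^{-2}s_W|W|^{1/2}.$$
With (4.1), this gives $|T_2|\lesssim S$.

For $T_3$ we integrate by parts as in [KP, HL]. First, $|\int U\partial_\lambda(b\cdot e)|\lesssim\sum_{\rm edge}\mu_W\lesssim M$. Next, for $i\le n$,
$$\int U\partial_ib_i=\int\lambda\,(\partial_iU\,\partial_\lambda b_i-\partial_\lambda U\,\partial_ib_i)=O(S).$$
Finally, let $\psi=\lambda^2\partial_\lambda m$. Then
$$2\int U\lambda\partial_tm=-\int\lambda^2\partial_\lambda U\,\partial_tm-\int U\partial_t\psi,\qquad\int U\partial_t\psi=\int\psi A\nabla u\cdot\nabla u+\int A\nabla U\cdot\nabla\psi .$$
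On $W$ we have $\lambda^2|\partial_tm|+|\nabla\psi|+\ell^{-1}|\psi|\lesssim\beta_W$. Since $s_W^2\lesssim s_W$, all these terms are $O(S)$.

*Step 5: absorption.* Let $\mathcal E=\sum s_W^2\mu_W$, summed over the finitely many non-exterior cubes. Edge cubes contribute $O(M)$. By Step 4, Cauchy–Schwarz and (4.4),
$$\mathcal E\lesssim M+\int\Theta A\nabla u\cdot\nabla u\lesssim M+S\lesssim M+(M\mathcal E)^{1/2}.$$
So $\mathcal E\lesssim M$. The cubes of $\mathcal W(\Delta)$ with $\alpha_W>\alpha_0$ also contribute $O(M)$ to $\sum s_W^2\mu_W$. Let $\varepsilon\to0$. ∎

The next argument adapts [KKiPT, DPP]. We include it because we need a statement involving only one cube.

**Proposition 4.2.** *Let $P$ be a pole for $\Delta$, and let $M(\Delta)\le M<\infty$. For Borel $E\subset\Delta$ with $|E|>0$,*
$$\omega^P(E)\ge c\exp\big(-C(1+M)|\Delta|/|E|\big).\tag{4.5}$$
*The density $k$ of the absolutely continuous part of $\omega^P$ satisfies*
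$$\langle k^{1/2}\rangle_\Delta^2\ge c(n,\Lambda,M)/|\Delta|.\tag{4.6}$$

*Proof.* By outer regularity we may assume that $E$ is a union of dyadic subcubes of $\Delta$. Let $\mu=\omega^P/\omega^P(\Delta)$, which is doubling on $\Delta$ by (F2). Let $L$ be a large constant, and define the integer $j_0\ge0$ by $L^{-j_0-1}<\mu(E)\le L^{-j_0}$.

For $1\le j\le j_0$, let $\mathcal F_j$ be the family of maximal $I\in\mathcal D(\Delta)$ with $\mu(E\cap I)>L^{-j}\mu(I)$. Let $O_j$ be their union and $O_0=E$. The sets $O_j$ increase. By maximality and doubling, for $I\in\mathcal F_j$,
$$\mu(O_{j-1}\cap I)\le L^{j-1}\mu(E\cap I)\le CL^{-1}\mu(I).\tag{4.7}$$
In particular, the families $\mathcal F_j$ are disjoint if $L$ is large. Choose two distinct children $I',I''$ of each $I\in\mathcal F_j$, and put
$$F=\bigcup_j\bigcup_{I\in\mathcal F_j}(I'\setminus O_{j-1}),\qquad u(Z)=\omega^Z(F).$$
For $I\in\mathcal F_j$ we have $F\cap(I\setminus O_{j-1})=I'\setminus O_{j-1}$.

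For $J\in\{I',I''\}$, let $Z_J$ be the point at height $\eta\ell(J)$ above the centre of $J$. By (F1), fix a small $\eta$ such that $\omega^{Z_J}(J^c)\le1/8$. By Harnack's inequality, (F2) and (4.7), we can then fix $L$ so that $\omega^{Z_J}(O_{j-1}\cap J)\le1/8$. Thus $u(Z_{I'})\ge3/4$ and $u(Z_{I''})\le1/4$. Local boundedness and Poincaré's inequality give
$$|I|\lesssim\int_{I\times(\eta\ell(I)/4,\ \ell(I))}\lambda|\nabla u|^2 .$$
These boxes have bounded overlap. By Proposition 4.1, $j_0|E|\le\sum_{j\ge1}|O_j|\lesssim(1+M)|\Delta|$. This proves (4.5).

For (4.6), let $E$ be the set $\{k\le4\langle k^{1/2}\rangle_\Delta^2\}\cap\Delta$, minus a Lebesgue null set carrying the singular part. Then $|E|\ge|\Delta|/2$ and $\omega^P(E)\le4\langle k^{1/2}\rangle_\Delta^2|\Delta|$. Apply (4.5). ∎

## 5. Proofs of Theorem 1(a) and Theorem 2

**Theorem 3.** *If $\sup_\Delta M(\Delta)\le M<\infty$, then $(RH_q)$ holds, with $q>1$ and constant depending only on $n,\Lambda,M$.*

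*Proof.* Let $P$ be a pole for $2\Delta$, and let $k$ be the density of the absolutely continuous part of $\omega^P$. By (4.6) and (F2), $\omega^P(\Delta')/|\Delta'|\le C\langle k^{1/2}\rangle^2_{\Delta'}$ for all $\Delta'\subset2\Delta$. Apply Lemma 2.2 and change the pole by (F2). ∎

For $\Delta$ of side $R$ and $h\in\mathbb R$, put $h_W=\ell(W)\lfloor h/\ell(W)\rfloor$ and
$$M_h^*(\Delta)=\frac1{|\Delta|}\sum_{W\in\mathcal W(\Delta)}\alpha(16W+h_We)^2\mu_W .$$
The cubes $W+i\ell(W)e$ with $0\le i<R/\ell(W)$ are dyadic subcubes of $\Delta\times[0,R)$ or $\Delta\times[R,2R)$, and each occurs at most $16$ times. So Proposition 3.3 gives, for every $A$,
$$\frac1R\int_0^RM_h^*(\Delta)\,dh\lesssim1.\tag{5.1}$$

**Proof of Theorem 1(a).** Rescale so that $r_0=1$. Let $W\in\mathcal W(\Delta)$ have side $\ell$, and let $|h'|\le\ell$. Apply Lemma 3.1(c) with $B=A(\cdot+(h_W-h')e)$. Since $8W-h'e\subset16W$, Lemma 3.1(b) gives $\alpha^B(8W)\lesssim\alpha^A(16W+h_We)$. Taking the infimum over $h'$, we get
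$$\alpha(4W)\lesssim\alpha(16W+h_We)+\rho(\ell)\qquad\text{for every }h.\tag{5.2}$$
Square, sum over the cubes with $\ell\ge2$, and average in $h$. By (5.1) and the monotonicity of $\rho$, these cubes contribute at most $C+C\sum_{k\ge1}\rho(2^k)^2\le C(1+K)$ to $M(\Delta)$.

Since $\theta(r)\to0$, the matrix $A_0$ satisfies (1.1). Its modulus $\rho$ vanishes identically, so (5.1) and (5.2) bound its whole sum $M(\Delta)$. By Lemma 3.1,
$$\alpha^A(4W)\lesssim\alpha^{A_0}(16W)+\theta(64\ell)=\alpha^{A_0}(16W+h_We)+\theta(64\ell).$$
By (5.1) for $A_0$, the cubes with $\ell\le2^{-7}$ therefore contribute at most $C(1+K)$. The boundedly many remaining generations contribute $O(1)$.

Thus $\sup_\Delta M(\Delta)\le C(1+K)$. Theorem 3 and Lemma 2.1 finish the proof. ∎

**Proof of Theorem 2.** Let $M_h(\Delta)$ be the quantity $M(\Delta)$ for $A(\cdot+he)$. Lemma 3.1(b) gives $M_h(\Delta)\lesssim M_h^*(\Delta)$. Applying (5.1) to translates of $A$ shows two things. First, $M_h(\Delta)<\infty$ for a.e. $h$. Second, $M_h(\Delta)\le C$ on at least half of every interval of length $\ell(\Delta)$.

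Let $Q_0=\Delta_0\times I_0$ be the cube of side $R$ centred at the origin. The point $P$ in the theorem is a pole for $\Delta_0$ in $\{\lambda>h\}$ for every $h\in I_0$. By (F1) and the maximum principle, $h\mapsto\omega_h^P$ is weakly continuous. So $d\nu=d\omega_h^P(z)\,dh$ defines a measure on $Q_0$, with $\nu(Q_0)\le R$. Let $k(z,h)$ be the lower dyadic density of $\omega_h^P$ at $z$. It is jointly measurable, and $k(\cdot,h)$ is the density of the absolutely continuous part of $\omega^P_h$.

Let $Q=\Delta\times I$ have side $\ell$, with $3Q\subset Q_0$. Take $h\in I$ and $h'\in I-\ell$. By (F1), $\omega_{h'}^Z(3\Delta)\gtrsim1$ for $Z\in\Delta\times\{h\}$. The maximum principle and (F2) give
$$\omega_h^P(\Delta)\lesssim\omega^P_{h'}(3\Delta)\lesssim\omega^P_{h'}(\Delta).\tag{5.3}$$
For at least half of the $h'\in I-\ell$, (4.6) and (F2) now yield
$$\langle k(\cdot,h')^{1/2}\rangle_\Delta^2\gtrsim\frac{\omega_{h'}^P(\Delta)}{|\Delta|}\gtrsim\frac{\nu(Q)}{|Q|}.$$
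Take square roots and integrate in $h'$. This gives $\nu(Q)/|Q|\lesssim\langle k^{1/2}\rangle_{3Q}^2$.

By Lemma 2.2, $\nu$ has an $L^q$ density on $\frac12Q_0$. Testing with products $\varphi(z)\psi(h)$, with $\varphi$ in a countable dense family, shows that a.e. slice of this density is the density of $\omega_h^P$. This proves the stated estimate.

Harnack's inequality gives $\omega_h^{P'}\ll\omega_h^P$ whenever $P'$ is earlier than $P$. Letting $R\to\infty$ through the integers, we obtain absolute continuity for a.e. $h$ and every pole.

Conversely, for a.e. $h$ we have $M_h(\Delta)<\infty$ for all rational cubes $\Delta$. The set $\{t<t_{P'}\}$ is covered by rational cubes whose poles are earlier than $P'$. So (4.5) shows that $dz\ll\omega_h^{P'}$ there. ∎

## 6. Proof of Theorem 1(b)

In this section matrices are symmetric and time-independent, and cubes are Euclidean. Let $\varpi_h^X$ and $G_h$ be the elliptic measure and Green function of $\{\lambda>h\}\subset\mathbb R^d$. We omit $h$ when it is $0$. Let $X_\Delta$ be the point at height $\ell(\Delta)$ above the centre of $\Delta$.

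We use the standard elliptic theory [CFMS, K]. This includes the analogues of (F1), (F2) and hence (5.3), the symmetry and size bounds of $G$, the Carleson and boundary Harnack estimates, and
$$\varpi^X(\Delta)\approx\ell(\Delta)^{d-2}G(X,X_\Delta)\qquad\text{if }\operatorname{dist}(X,\Delta)\ge2\ell(\Delta).\tag{6.1}$$

We first find a good height, by an averaged form of Dahlberg's difference argument [KS, Appendix]. We then transfer the estimate to height $0$.

**Lemma 6.1.** *There is $\delta=\delta(n,\Lambda)>0$ with the following property. For every symmetric $B$ satisfying (1.1) and every $\Delta_1$, there is $h$ such that the Poisson kernel $k$ of $B(\cdot+he)$ with pole $X_{\Delta_1}$ exists on $\Delta_1$ and satisfies $\langle k^{2+\delta}\rangle_{\Delta_1}^{1/(2+\delta)}\lesssim1/|\Delta_1|$.*

*Proof.* Let $Q=\Delta\times I$ be any cube of side $\ell$. Let $Y=Y_Q$ be the point above its centre with $\lambda=\sup I+\ell$. For $h<h'\le\sup I$, let $\Gamma(h,h')$ be the value at $Y$ of the solution $G_h(\cdot,Y)-G_{h'}(\cdot,Y)$. Thus
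$$\Gamma(h,h')=\int G_h((y,h'),Y)\,d\varpi_{h'}^Y(y).$$
This quantity is nonnegative and additive over adjacent intervals, and $\Gamma(\inf I-\ell,\sup I)\lesssim\ell^{2-d}$.

Partition $\Delta$ into dyadic cubes $\Delta'$ of small side $s$, with centres $y'$. For $y\in\Delta'$ and $h\in I$, Harnack's inequality, monotonicity in the domain, symmetry and (6.1) give
$$G_{h-s}((y,h),Y)\gtrsim G_h((y',h+s),Y)\approx s^{2-d}\varpi_h^Y(\Delta').$$
Hence $\Gamma(h-s,h)\gtrsim s\sum_{\Delta'}\varpi_h^Y(\Delta')^2/|\Delta'|$. By additivity, $\int_I\Gamma(h-s,h)\,dh\lesssim s\ell^{2-d}$. Let $s\to0$ and use monotone and martingale convergence. We find that $\varpi^Y_h$ has a density $k^Y(\cdot,h)$ on $\Delta$ for a.e. $h\in I$, and
$$\langle(k^{Y_Q})^2\rangle_Q\lesssim|\Delta|^{-2}.\tag{6.2}$$

Fix a cube $Q_0$ with base $2\Delta_1$, and put $X=Y_{Q_0}$. If $3Q\subset Q_0$, then change of pole, (6.2) and (5.3) give
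$$\langle(k^X)^2\rangle_Q^{1/2}\lesssim\sup_{h\in I}\frac{\varpi^X_h(\Delta)}{|\Delta|}\lesssim\langle k^X\rangle_{3Q}.$$
Gehring's lemma and (6.2) for $Q_0$ bound $k^X$ in $L^{2+\delta}(\frac12Q_0)$. Choose $h$ by Fubini's theorem, and move the pole by Harnack's inequality. ∎

Let $S_j=\{2^j<\lambda<2^{j+1}\}$, and tile $S_j$ by cubes $W$ of side $2^j$.

**Lemma 6.2.** *If $v(X)=\int f\,d\varpi^X$ with $f\ge0$ bounded, then $\int_{S_j}G(X,Y)v(Y)\,dY\lesssim4^jv(X)$ for all $X$ and $j$.*

*Proof.* For a cube $W$ of side comparable to its distance from the boundary, the potential $\int_WG(\cdot,Y)\,dY$ is $O(\ell(W)^2)$. The maximum principle outside $W$ and Harnack's inequality give
$$\int_WG(X,Y)v(Y)\,dY\lesssim\ell(W)^2v(X).\tag{6.3}$$

Put $r=2^j$. By linearity, assume that $f$ is supported in a cube of side $r$ centred at $Z_0$. The part of $S_j$ within distance $C_0r$ of $\{X,Z_0\}$ is handled by (6.3).

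For $s=2^iC_0r$ with $i\ge0$, consider the part of $S_j$ at distance between $s$ and $2s$ from $\{X,Z_0\}$. It is covered by boundedly many boxes $\Delta\times(r,2r)$ with $\ell(\Delta)=cs$ and $\operatorname{dist}(\Delta,\{X,Z_0\})\ge s/2$. Here $c$ is small, and then $C_0$ is large.

On such a box, the boundary Hölder and Carleson estimates give $v\lesssim(r/s)^\gamma v(X_\Delta)$. By (6.1) at scales $r$ and $cs$,
$$\int_{\Delta\times(r,2r)}G(X,Y)\,dY\lesssim r^2\varpi^X(\Delta)\lesssim r^2s^{d-2}G(X,X_\Delta).$$
By (6.3) and Harnack's inequality, $s^{d-2}G(X,X_\Delta)v(X_\Delta)\lesssim v(X)$. So the box contributes $O(2^{-i\gamma}r^2v(X))$. Sum over $i$. ∎

The next lemma is a version of the square-Dini perturbation theorems of [FJK, FKP], with averages in place of suprema.

**Lemma 6.3.** *There is $\sigma=\sigma(n,\Lambda)<\infty$ with the following property. Let $B_0,B_1$ be symmetric and satisfy (1.1), and suppose*
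$$\sum_j\epsilon_j^2\le K_1,\qquad\text{where }\epsilon_j=\sup_{W\subset S_j}\langle|B_0-B_1|^\sigma\rangle_W^{1/\sigma}.$$
*Then for all $p>1$, all $X$ and all Borel $f\ge0$,*
$$\Big(\int f\,d\varpi^X_{B_1}\Big)^p\le C(n,\Lambda,K_1,p)\int f^p\,d\varpi_{B_0}^X.$$

*Proof.* We may assume $p\le2$. Suppose first that $K_1\le c(p-1)$, with $c$ small. By approximation it suffices to treat $f=\kappa+f_0$, where $\kappa>0$ and $0\le f_0\in C_c^\infty$.

Let $u$ be the $B_1$-solution with data $f$, and $v$ the $B_0$-solution with data $f^p$. Both have finite energy and are bounded above and away from zero. So $\Xi=\sup u^p/v$ is finite, and $u^p-v\in\dot H^1_0$.

Fix $X$ and a tile $W_0$ whose closure contains $X$. Let $g\in\dot H^1_0$ solve $-\operatorname{div}B_0\nabla g=|W_0|^{-1}1_{W_0}$. This function is positive and bounded. Test the equations for $g$, $v$ and $u$ with $u^p-v$, $g$ and $pu^{p-1}g$ respectively. This gives
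$$\begin{aligned}\langle u^p-v\rangle_{W_0}&=-p(p-1)\int gu^{p-2}B_1\nabla u\cdot\nabla u+\int(B_0-B_1)\nabla(u^p)\cdot\nabla g\\&\le\frac C{p-1}\int|B_0-B_1|^2\,u^p\,\frac{|\nabla g|^2}g .\end{aligned}$$

The Meyers, Caccioppoli and Harnack estimates give an exponent $r>2$ such that $\langle|\nabla g|^r\rangle_W^{1/r}\lesssim\ell(W)^{-1}\inf_Wg$ for every tile $W$. For tiles near $W_0$ this uses $g\approx\ell(W_0)^{2-d}$ there. Define $\sigma$ by $2/\sigma+2/r=1$. By Hölder's inequality, Harnack's inequality, and Lemma 6.2 averaged over $W_0$, the last integral is at most
$$C\,\Xi\sum_j\epsilon_j^2\,4^{-j}\int_{S_j}vg\le C\,\Xi K_1v(X).$$
Harnack's inequality on $W_0$ now gives $\Xi\le C+C\,\Xi K_1/(p-1)$. Hence $\Xi\le2C$ if $c$ is small.

In general, divide the segment from $B_0$ to $B_1$ into $L$ equal steps, and use the exponent $p^{1/L}$ at each step. The smallness condition holds for large $L$, because
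$$K_1/L^2\le c(\log p)/L\le c(p^{1/L}-1).$$
Compose the $L$ inequalities, applied to successive powers of $f$. ∎

Consider the estimate
$$\int_\Delta(k^{X_\Delta})^2\lesssim|\Delta|^{-1},\tag{6.4}$$
which includes the existence of the kernel on $\Delta$. Apply Lemma 6.3 with $p=2/(2+\delta)'>1$, then Hölder's inequality, Lemma 6.1 and duality. This proves:

> $(\ast)$ Given $B$ and $\Delta$, there is $h$ such that (6.4) holds on $\Delta$ for every $B_1$ satisfying the hypothesis of Lemma 6.3 with $B_0=B(\cdot+he)$. The constant depends only on $n$, the ellipticity constants and $K_1$.

We now prove (6.4) for $A$, again with $r_0=1$. Let $R=\ell(\Delta)$.

*Small cubes.* Let $R\le1$. The trace $A_0$ is symmetric and time-independent, and it equals all its vertical translates. Apply $(\ast)$ with $B=A_0$, taking $B_1=A$ for $\lambda<10$ and $B_1=A_0$ for $\lambda\geq10$. The hypothesis follows from the condition on $\theta$. By (6.1) and the boundary Harnack principle, the elliptic measures of $A$ and $B_1$ with pole $X_\Delta$ are comparable on $\Delta$. This gives (6.4) for $A$, as in [FJK].

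*Large cubes.* Let $R>1$. Take $h$ from $(\ast)$ for $B=A$ and the cube $3\Delta$, and put $B_0=A(\cdot+he)$. For $j\ge6$ choose $h_j$ with
$$|h_j|\le2^{j/2},\qquad\|B_0-A(\cdot+h_je)\|_\infty\le\rho(2^{j/2})+2^{-j}.$$
Define a continuous map $\psi:[1,\infty)\to[0,\infty)$ by
$$\psi(\lambda)=\lambda-1\ \text{ on }[1,64],\qquad\psi(\lambda)=\lambda+h_j\ \text{ on }[2^j+4\cdot2^{j/2},\,2^{j+1}],$$
and by affine interpolation in the gaps. Then $\frac12\le\psi'\le\frac32$.

For $\lambda>1$, let $B_1$ be the coefficient matrix of the pullback of $\operatorname{div}A\nabla$ under $(x,\lambda)\mapsto(x,\psi(\lambda))$. For $\lambda<1$, let $B_1=B_0$. Then $B_1$ is symmetric and uniformly elliptic. For $j\geq6$ it equals $A(\cdot+h_je)$ on $S_j$, outside a layer of relative thickness $4\cdot2^{-j/2}$. Hence $\epsilon_j=0$ for $j<0$, and
$$\epsilon_j\lesssim\rho(2^{j/2})+2^{-j/(2\sigma)}\qquad(j\ge0).$$
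By (1.2), $\sum\epsilon_j^2\lesssim1$. So (6.4) holds for $B_1$ on $3\Delta$.

Partition $\Delta$ into equal cubes $\Delta'$ with side in $(\frac12,1]$. Under $\psi$, the elliptic measure of $B_1$ in $\{\lambda>1\}$ is that of $A$ in $\{\lambda>0\}$, and $\psi(3R)\approx R$. The argument for the first inequality in (5.3), with Harnack's inequality, therefore gives
$$\varpi_A^{X_\Delta}(\Delta')\lesssim\varpi_{B_1}^{X_{3\Delta}}(3\Delta').$$
By change of pole and the small-cube case,
$$\int_\Delta(k_A^{X_\Delta})^2\lesssim\sum_{\Delta'}\varpi_A^{X_\Delta}(\Delta')^2\lesssim\int_{3\Delta}(k_{B_1}^{X_{3\Delta}})^2\lesssim|\Delta|^{-1}.$$
This proves (6.4) at all scales.

*Return to the parabolic equation* (compare [LN]). Let $P=(X,t)$ be a pole for a parabolic boundary cube $\Delta\times J_0$ of side $R$. Let $E\subset\mathbb R^n$ be Borel and $J$ a time interval. For $R^2\le\tau\le2R^2$, Harnack's inequality and time invariance give
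$$\omega^{(X,t)}(E\times J)\lesssim\omega^{(X,t+\tau)}(E\times J)=\omega^{(X,t)}(E\times(J-\tau)).$$
Averaging in $\tau$, we get
$$\omega^P(E\times J)\lesssim R^{-2}|J|\,\omega^P(E\times\mathbb R)=R^{-2}|J|\,\varpi^X(E).$$
Thus $k^P(y,s)\lesssim R^{-2}k^{X_\Delta}(y)$ on $\Delta\times J_0$, and (6.4) yields $(RH_2)$. Lemma 2.1 completes the proof. ∎
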